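# Harder–Narasimhan theory for the J-flow and the inverse σ_k-flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the inverse $\sigma_k$-flows, including the $J$-flow, on any compact Kähler manifold, with no symmetry or stability assumption. The distribution of the moment map converges to a Harder–Narasimhan measure defined by intersection numbers on blow-ups. This gives an Atiyah–Bott formula for the infimum of every convex energy. The measure comes from a canonical increasing family of singular solutions. The flow converges to the first of them, smoothly outside an analytic set, and the whole family describes the potential up to a uniform error $o(t)$.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n\ge2$. Put $\beta=[\omega]$ and $dV=\omega^n/\beta^n$. Let $\alpha$ be a Kähler class, $\chi_0\in\alpha$ any Kähler form, and $\chi_u=\chi_0+dd^cu$.

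Fix $a_1,\dots,a_n\ge0$, not all zero. For a positive form $\chi$ with $\omega$-eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, put $x_i=1/\lambda_i$ and
$$h(\chi)=\sum_j a_j\sigma_j(x),\qquad \Theta(\chi)=h(\chi)\chi^n=\sum_ja_j\binom nj\chi^{n-j}\wedge\omega^j .$$
Let $F\in C^\infty(0,\infty)$ satisfy $F'<0$ and $sF''(s)+F'(s)\le0$. We study
$$\dot\varphi_t=F(h(\chi_t)),\qquad \chi_t=\chi_{\varphi_t},\qquad \varphi_0=0. \tag{1.1}$$
Up to adding a linear function of $t$, the case $h=\sigma_k$ contains all the flows of Fang and Lai [FL]. The case $h=\sigma_1$, $F(s)=-s$ is the $J$-flow, for which $h$ is Donaldson's moment map.

### Previous results

The flow converges smoothly exactly when a cone condition holds [SW, FLM, FL2]. Fang and Lai [FL] described its degeneration under the Calabi ansatz, and asked how degeneration reflects the algebraic geometry of $X$ in general.

* In the *semistable* case, Murakami [Mu] constructed unique weak solutions for general $h$ and proved weak convergence for $F(s)=-s$. Regularity off the null locus is proved in [FM, FLZZ].
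* For the *unstable $J$-flow*, Liu [Liu] proved a conjecture of Datar, Mete and Song [DMS]. The flow converges, smoothly off an analytic set, to the unique weak solution of minimal slope.

The limit current does not describe the volume and energy that disappear into the singular set. Datar, Mete and Song [DMS, §1.2] proposed that these, and the infimum of the moment-map energy, should be governed by an analogue of the Harder–Narasimhan filtration. A lower bound for the infimum is proved in [LS], and the infimum is computed for symmetric examples in [LS, DMS]. We construct the filtration in general and show that it governs the flow.

### Results

Below, $T$ denotes a closed positive current in $\alpha$, and brackets denote non-pluripolar products. Define
$$\operatorname{vol}T=\int_X\langle T^n\rangle,\qquad \deg T=\int_X\langle\Theta(T)\rangle,$$
$$\zeta=\inf_{\operatorname{vol}T>0}\frac{\deg T}{\operatorname{vol}T},\qquad \mathcal A(c)=\sup_T\,(c\operatorname{vol}T-\deg T)_+ .$$
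The convex function $\mathcal A$ is the Legendre transform of the "Harder–Narasimhan polygon", the lower convex hull of $0$ and the points $(\operatorname{vol}T,\deg T)$. We call $\mu=\mathcal A''$ the *Harder–Narasimhan measure*. For a Kähler form $\chi\in\alpha$, let $\mu_\chi$ be the push-forward of $\chi^n$ under $h(\chi):X\to\mathbb R$.

**Theorem A.**

1. For every $c\in\mathbb R$,
$$\inf_{\chi}\int_X(c-h(\chi))_+\,\chi^n=\mathcal A(c)=\sup_L\,\big(cL^n-\Theta(L)\big)_+ .$$
Here $\chi$ ranges over Kähler forms in $\alpha$. The class $L=\pi^*\alpha-[D]$ ranges over nef classes on Kähler modifications $\pi:Y\to X$, with $D$ an effective $\mathbb R$-divisor, and $\Theta(L)$ is computed with $\pi^*\beta$.
2. The measure $\mu$ has mass $\alpha^n$ and compact support in $[\zeta,\infty)$, where $\zeta>0$. It has an atom at $\zeta$ and a locally bounded density on $(\zeta,\infty)$.
3. For every $F$ and $\chi_0$, we have $\mu_{\chi_t}\to\mu$ weakly. For every convex $\Phi$ on $(0,\infty)$,
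$$\inf_\chi\int_X\Phi(h(\chi))\chi^n=\lim_{t\to\infty}\int_X\Phi(h(\chi_t))\chi_t^n=\int\Phi\,d\mu .$$

For $A\ge0$ put $h_A(\chi)=h(\chi)+A\,dV/\chi^n$. This is an operator of the same type, with a different $a_n$. We write $h_A(T)\le c$ if the absolutely continuous part $T_{ac}$ is positive definite and satisfies $h_A(T_{ac})\le c$ almost everywhere.

**Theorem B.** For each $c\ge\zeta$ there is exactly one $T_c=\chi_0+dd^cu_c\geq 0$, normalized by $\sup u_c=0$, with $h_{\mathcal A(c)}(T_c)\le c$. Moreover:

1. $c\langle T_c^n\rangle-\langle\Theta(T_c)\rangle=\mathcal A(c)\,dV$ and $\operatorname{vol}T_c=\mu([\zeta,c])$.
2. If $c<c'$, then $u_c\le u_{c'}+O(1)$.
3. There is a proper analytic subset $Z\subset X$ outside which every $T_c$ is a smooth Kähler form. For every $F$ and $\chi_0$, $\chi_t\to T_\zeta$ as currents and in $C^\infty_{loc}(X\setminus Z)$.

Thus the limit $T_\zeta$ solves $h=\zeta$ and carries exactly the atom of $\mu$. The volume that disappears into $Z$ carries the rest of $\mu$.

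**Theorem C.** Uniformly on $X$, as $t\to\infty$,
$$0\le\varphi_t-\sup_{c\ge\zeta}\big(u_c+tF(c)\big)\le o(t).$$
In particular, at every point $x$,
$$\varphi_t(x)/t\to F(\rho(x)),\qquad \rho(x)=\inf\{c\ge\zeta:\ u_c(x)>-\infty\}.$$
The sets $\{\rho\ge c\}$, $c>\zeta$, are proper analytic subsets of $X$.

Theorems A and C, and the filtration $(T_c)_{c>\zeta}$, are new already for the $J$-flow. The assertions on existence, uniqueness, regularity and convergence for $T_\zeta$ recover Liu's theorem for the $J$-flow, and extend it to all $h$ and $F$. We do not prove Gromov–Hausdorff convergence, or convergence of rescaled metrics near $Z$.

Fang and Lai also conjectured that the solution is bounded on the boundary of the stable cone. For the $J$-equation this holds if a smooth boundary subsolution exists [FZ]. Section 8 shows that it fails without such a hypothesis.

**Credit for methods.** The convolution arguments in Lemma 3.3 follow [Ch, Mu, Liu]. Time averages, and regularized maxima for uniqueness, are used in [Liu]. The small negative twist comes from [Ch, DP], and the estimates in §6 adapt [Sz, PT, Liu]. The minimum over an orbit in Lemma 4.2 is the Collatz–Wielandt device from nonlinear Perron–Frobenius theory.

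## 2. Quoted results

We use Bedford–Taylor theory and the basic properties of non-pluripolar products [BEGZ]. These include plurifine locality, and the fact that a current with minimal singularities in a nef and big class has full mixed masses. Less singular potentials have larger volume [WN].

The Monge–Ampère energy $E$ satisfies $E(0)=0$ and $dE=\chi_\varphi^n$. For bounded $\chi_0$-psh functions $u\ge v$,
$$\int(u-v)\chi_u^n\le E(u)-E(v),\qquad \int(u-v)\chi_v^n\le(n+1)\big(E(u)-E(v)\big). \tag{2.1}$$

**(E1)** [DR]. If $g$ is a minimum of finitely many smooth functions, the largest $\chi_0$-psh function $w\le g$ has bounded $dd^cw$, and $\chi_w^n=0$ on $\{w<g\}$.

**(E2)** [DDL, §§2–3; DT]. Let $\chi$ be Kähler and $T=\chi+dd^cu\ge0$ with $\operatorname{vol}T>0$. Let $w$ be the regularized supremum of the $\chi$-psh functions $v\le0$ with $v\le u+O(1)$, and put $S=\chi+dd^cw$. Then $\langle S^n\rangle$ is carried by $\{w=0\}$. For every $j$, the measure $\langle S^j\rangle\wedge\omega^{n-j}$ has the same mass as $\langle T^j\rangle\wedge\omega^{n-j}$, and it equals $\chi^j\wedge\omega^{n-j}$ on $\{w=0\}$.

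Let $P(\chi)$ be $h(\chi)$ with $x_1$ replaced by $0$. This is the maximum over $i$ of $h|_{x_i=0}$, and it is unchanged when $h$ is replaced by $h_A$. Both $h$ and $P$ are convex in $\chi$ (see Lemma 3.1), nonincreasing in $\chi$, and nondecreasing in $\omega$. We extend them to semipositive forms by monotone limits. The inequality $P(T)\le c$ refers to $T_{ac}$ almost everywhere.

We say that $\psi$ has *analytic singularities* if it is locally $b\log\sum|f_i|^2+O(1)$, it is smooth off its poles, and $\pi^*\chi_\psi$ is a smooth form plus an effective $\mathbb R$-divisor for some composition of blow-ups $\pi$.

**(R)** *Let $q\in\{h,P\}$, and suppose $\chi_u\ge0$ and $q(\chi_u)\le c$. For every $\epsilon>0$ there is $\psi\ge u-O(1)$ with analytic singularities such that $\chi_\psi$ is a Kähler current and $q(\chi_\psi)\le c+\epsilon$.*

Indeed, the Bergman regularization of [FLZZ, §2.2], which extends that of [Liu], gives $u_j\searrow u$ with analytic singularities and $q(\chi_{u_j}+\epsilon_j\omega)\le c$, where $\epsilon_j\to0$. Take $\psi=u_j/(1+C\epsilon_j)$, with $C\chi_0\ge2\omega$ and $j$ large. We use (R) only for the second equality in Theorem A(1) and in §§6–7.

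## 3. The flow and weak subsolutions

We use two kinds of operator $G$:

* **(a)** $G=F\circ h$, on all positive forms;
* **(b)** $G=-f$ with $f=h-\varepsilon\sigma_n(x)$, on the convex set $\{h<K\}$.

In (b), $\varepsilon>0$ is a small constant depending only on $K$, $n$ and the $a_j$. Write $G_i=\partial G/\partial\lambda_i$.

**Lemma 3.1.** In both cases $G_i>0$, $\lambda_iG_i\ge\lambda_1G_1$, and $-G''(\xi,\xi)\ge G_1\xi_1^2/\lambda_1$. In particular $G$ is concave. In case (b), $f\ge\max(h/2,P)$.

*Proof.* Write $h=\sum_I a_Ix_I$, with $x_I=\prod_{i\in I}x_i$. Put $S_i=\sum_{I\ni i}a_Ix_I$, $\eta_i=\xi_i/\lambda_i$ and $\eta_I=\sum_{i\in I}\eta_i$. Then $S_i\ge S_1$, $P=h-S_1$, and
$$\lambda_i\,\partial_ih=-S_i,\qquad h''(\xi,\xi)=\sum_I a_Ix_I\eta_I^2+\sum_iS_i\eta_i^2 .$$
By Cauchy–Schwarz, $(h'\xi)^2\le h\sum a_Ix_I\eta_I^2$. Since $F''\le|F'|/h$, case (a) follows.

For (b), fix $k$ with $a_k>0$. Let $I(i)$ consist of $i$ and the indices of the $k-1$ largest remaining $x_j$. Every $x_j$ with $j\notin I(i)$ is at most the $k$-th largest entry of $x$, hence at most $(K/a_k)^{1/k}$. Therefore $S_i\ge a_kx_{I(i)}\ge\kappa\sigma_n$ for a constant $\kappa>0$.

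Take $\varepsilon\le\kappa/2$. Then $\lambda_iG_i=S_i-\varepsilon\sigma_n>0$, the bounds on $f$ hold, and
$$-G''(\xi,\xi)-G_1\xi_1^2/\lambda_1\ge\sigma_n\Big[\frac\kappa2\Big(\eta_{I(1)}^2+\sum_{i\ne1}\eta_i^2\Big)-\varepsilon\Big(\sum_i\eta_i\Big)^2\Big].$$
The first quadratic form is positive definite, so the right side is nonnegative for small $\varepsilon$. ∎

Let $\mathcal L$ be the linearization of $G$, acting on $(1,1)$-forms or, through $dd^c$, on functions.

**Lemma 3.2.** The flow $\dot\varphi=G(\chi_\varphi)$, $\varphi_0=0$, exists for all time; in case (b) we assume $h(\chi_0)<K/2$. Along it, $h$ stays between positive constants and $\lambda_1+|\nabla\varphi_t|\le e^{C(1+t)}$. At the centre of normal coordinates for $\omega=(g_{i\bar j})$ that diagonalize $\chi$,
$$(\partial_t-\mathcal L)\log(\chi_{1\bar1}/g_{1\bar1})\le C_0\sum_iG_i, \tag{3.1}$$
where $C_0$ depends only on $\omega$.

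*Proof.* Since $(\partial_t-\mathcal L)\dot\varphi=0$, the function $G$ stays in its initial range. In case (b) this gives $h\le2f\le2\max h(\chi_0)<K$.

Differentiating the equation twice and using $d\chi=0$ gives
$$(\partial_t-\mathcal L)\chi_{1\bar1}\le C\sum_i G_i\lambda_i+\sum_{i,j}G_{ij}\,\partial_1\chi_{i\bar i}\,\overline{\partial_1\chi_{j\bar j}}+\sum_{i\ne j}\frac{G_i-G_j}{\lambda_i-\lambda_j}|\partial_1\chi_{i\bar j}|^2 .$$
The quotients are nonpositive by concavity. Lemma 3.1 gives $(G_i-G_1)/(\lambda_1-\lambda_i)\ge G_i/\lambda_1$, with quotients read as limits when eigenvalues coincide. As $\partial_1\chi_{i\bar1}=\partial_i\chi_{1\bar1}$, the last two sums total at most $-\sum_iG_i|\partial_i\chi_{1\bar1}|^2/\lambda_1$. This proves (3.1). Since $\chi_{1\bar1}/g_{1\bar1}\le\lambda_1$ with equality at the centre, (3.1) applies to $\log\lambda_1$ in maximum principle arguments.

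We have $\sum G_i\lambda_i\le C$ and $|\varphi|\le Ct$. The maximum principle for $\log\lambda_1-N\varphi$, with $N\chi_0\ge C_0\omega$, gives $\lambda_1\le e^{C(1+t)}$. The upper bound on $h$ then bounds $\lambda_n$ from below, and the Laplacian bound controls the gradient. The complex parabolic Evans–Krylov estimate [Chu] and Schauder theory give long-time existence. ∎

**Lemma 3.3.**

1. Let $q\in\{h,P\}$. If Kähler forms $\chi_j$ converge weakly to $T$ and $\int(q(\chi_j)-c)_+dV\to0$, then $q(T)\le c$.
2. If $h(T)\le c$, then $\operatorname{vol}T>0$ and $c\langle T^n\rangle-\langle\Theta(T)\rangle\ge cT_{ac}^n-\Theta(T_{ac})$.

*Proof.* Work in a small coordinate ball with a constant form $\hat\omega$ such that $\hat\omega\le\omega\le(1+\epsilon)\hat\omega$. Hats denote objects formed with $\hat\omega$, and $\varrho_\delta$ is a radial mollifier.

(1) Jensen's inequality gives $\hat q(\chi_j*\varrho_\delta)\le q(\chi_j)*\varrho_\delta$. Hence $\hat q(T*\varrho_\delta)\le c$. Now $T*\varrho_\delta\to T_{ac}$ almost everywhere. Let $\delta\to0$ and then $\epsilon\to0$.

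(2) Write $T=dd^cU$, and choose a quadratic $Q$ with $\hat h(dd^cQ)\le c$. Put $S=dd^c\max(U,Q-m)$, with $m$ such that $\{U=Q-m\}$ is Lebesgue null. By plurifine locality $\hat h(S)\le c$. By Jensen's inequality, $S_\delta=S*\varrho_\delta$ satisfies $cS_\delta^n-\hat\Theta(S_\delta)\ge0$. Bedford–Taylor convergence and Fatou's lemma give
$$cS^n-\hat\Theta(S)\ge cS_{ac}^n-\hat\Theta(S_{ac}),\qquad S^n\ge S_{ac}^n .$$
Restrict to $\{U>Q-m\}$ and let $m\to\infty$. Finally use $(1+\epsilon)^{-n}\Theta\le\hat\Theta\le\Theta$ and let $\epsilon\to0$. ∎

**Lemma 3.4.** Let $(f,q)=(h,h)$, or let $f$ be as in (b) and $q=P$. For the flow $\dot\varphi=-f$, put $\gamma=\liminf_{t\to\infty}(-\max_X\varphi_t)/t$. Then
$$0<\gamma\le\frac1{\alpha^n}\int f(\chi_0)\chi_0^n,$$
and some $T$ satisfies $q(T)\le\gamma$.

*Proof.* We have $\gamma\ge\min f(\chi_0)>0$. The integral $\int f(\chi)\chi^n$ is cohomological, so $-t\int f(\chi_0)\chi_0^n=E(\varphi_t)\le\alpha^n\max\varphi_t$. This gives the upper bound.

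Put $\bar\chi_t=t^{-1}\int_0^t\chi_s\,ds$. By convexity,
$$q(\bar\chi_t)\le f(\bar\chi_t)\le-\frac{\varphi_t}t=-\frac{\max\varphi_t}t+\frac{\max\varphi_t-\varphi_t}t .$$
The last term tends to $0$ in $L^1(dV)$, by compactness of normalized $\chi_0$-psh functions. Apply Lemma 3.3(1) to a weak limit of $\bar\chi_t$ along times realizing $\gamma$. ∎

## 4. The min–max formula and the currents $T_c$

**Lemma 4.1.** For all $T$, all Kähler $\chi\in\alpha$ and all $c$,
$$c\operatorname{vol}T-\deg T\le\int(c-h(\chi))_+\chi^n .$$

*Proof.* We may assume $\operatorname{vol}T>0$. With $w$ and $S$ as in (E2), the left side equals $c\operatorname{vol}S-\deg S$. This is at most $\int_{\{w=0\}}(c\chi^n-\Theta(\chi))$. ∎

Let $\gamma(A)$ be the constant of Lemma 3.4 for the flow $\dot\varphi=-h_A$.

**Lemma 4.2.** If $c<\gamma(A)$, then $\inf_\chi\int(c-h(\chi))_+\chi^n\le A$.

*Proof.* Choose $c<c'<\gamma(A)$ and $\tau$ with $\varphi_\tau+c'\tau<0$ on $X$. For $0\le j\le N$ put $t_j=j\tau/N$ and $g_j=\varphi_{t_j}+c't_j$. Let $g=\min_jg_j$.

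Suppose $g(x)=g_j(x)$. Then $j\ge1$, because $g_N<0=g_0$. Since $g_j(x)\le g_{j-1}(x)$, we get $\dot\varphi_{t_j}(x)+c'\le O(1/N)$. For large $N$, therefore, $h_A(\chi_{t_j})\ge c$ on $\{g=g_j\}$. Equivalently,
$$c\chi_{t_j}^n-\Theta(\chi_{t_j})\le A\,dV\quad\text{on }\{g=g_j\}.$$

Let $w$ be the envelope of $g$ from (E1). It lies in $W^{2,p}$ for all finite $p$, so $\chi_w=\chi_{t_j}$ almost everywhere on $\{w=g_j\}$. Off these sets $\chi_w^n=0$. Hence $c\chi_w^n-\Theta(\chi_w)\le A\,dV$ almost everywhere.

Mollify $w$ in charts and patch with a partition of unity. Since $w\in C^1$, the resulting smooth functions $w_\delta$ satisfy $\chi_{w_\delta}\ge-o(1)\chi_0$, and $dd^cw_\delta\to dd^cw$ boundedly almost everywhere. Multiplying $w_\delta$ by suitable constants tending to $1$ gives Kähler potentials. Dominated convergence finishes the proof. ∎

**Proof of Theorem A(1), and existence of $T_c$.** Lemma 3.4 gives $T$ with $h_A(T)\le\gamma(A)$. Lemma 3.3(2) then gives $\gamma(A)\operatorname{vol}T-\deg T\ge A$ with $\operatorname{vol}T>0$. In particular $\gamma(A)\ge\zeta$. Using Lemmas 4.1 and 4.2 and letting $c\uparrow\gamma(A)$, we get
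$$A\le\mathcal A(\gamma(A))\le\inf_\chi\int(\gamma(A)-h)_+\chi^n\le A .$$
The convex function $\mathcal A$ vanishes exactly on $(-\infty,\zeta]$, so it is strictly increasing on $[\zeta,\infty)$. Thus $\gamma(\mathcal A(c))=c$ for $c\ge\zeta$, and $\zeta=\gamma(0)>0$. This proves the existence of $T_c$ and the first equality of A(1) for $c\ge\zeta$. For $c<\zeta$ both sides vanish by monotonicity.

For the second equality, let $L=\pi^*\alpha-[D]$ be nef with $L^n>0$, and let $S\in L$ have minimal singularities. Then $T=\pi_*(S+[D])$ has volume $L^n$ and degree $\Theta(L)$. Hence $cL^n-\Theta(L)\le\mathcal A(c)$.

Conversely, let $c>\zeta$ and apply (R) to $T_c$ and $h_{\mathcal A(c)}$. Write $\pi^*\chi_\psi=\vartheta+[D]$ with $\vartheta$ smooth and semipositive, and put $L=[\vartheta]$. Integrating the inequality in (R) gives $(c+\epsilon)L^n-\Theta(L)\ge\mathcal A(c)$. Since $L^n\le\alpha^n$, we may let $\epsilon\to0$. ∎

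**The equation and uniqueness.** Let $c\ge\zeta$ and $A=\mathcal A(c)$, and suppose $h_A(T)\le c$. Then
$$c\langle T^n\rangle-\langle\Theta(T)\rangle\ge cT_{ac}^n-\Theta(T_{ac})\ge A\,dV .$$
The left side has mass at most $A$, so both inequalities are equalities. This is the equation in B(1). It also shows that $h_A(T_{ac})=c$ almost everywhere, for every such $T$.

Let $\chi_u$ and $\chi_v$ be two such currents. Put $w=\log(e^u+e^v)$ and $p=e^{u-w}$. Then $w$ is $\chi_0$-psh, and almost everywhere
$$(\chi_w)_{ac}\ge p(\chi_u)_{ac}+(1-p)(\chi_v)_{ac}+p(1-p)\,d(u-v)\wedge d^c(u-v).$$
This is an identity for smooth potentials, and follows in general by local mollification and Fatou's lemma. By convexity and strict monotonicity, $h_A(\chi_w)\le c$, strictly where $d(u-v)\ne0$. The previous paragraph forces $d(u-v)=0$ almost everywhere. As $u-v\in W^{1,1}$, it is constant. ∎

**Proof of Theorem A(2).** For $c\ge\max h(\chi_0)$, Lemma 4.1 gives $\mathcal A(c)=c\alpha^n-\deg\chi_0$. So $\mu$ has mass $\alpha^n$ and support in $[\zeta,\max h(\chi_0)]$. Since $\mathcal A(c)\ge(c-\zeta)\operatorname{vol}T_\zeta$, we have $\mu(\{\zeta\})\ge\operatorname{vol}T_\zeta>0$.

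Let $c,c'>\zeta$, $A=\mathcal A(c)$, $A'=\mathcal A(c')$ and $T=(T_c+T_{c'})/2$. Log-concavity of the determinant gives
$$\frac{\sqrt{AA'}\,dV}{T_{ac}^n}\le\frac12\Big(\frac{A\,dV}{T_{c,ac}^n}+\frac{A'\,dV}{T_{c',ac}^n}\Big).$$
Hence $h_{\sqrt{AA'}}(T)\le(c+c')/2$, and Lemma 3.3(2) yields $\mathcal A((c+c')/2)\ge\sqrt{AA'}$.

Thus $\mathcal A$ is both convex and log-concave on $(\zeta,\infty)$. It follows that $0\le\mathcal A''\le(\mathcal A')^2/\mathcal A$ there, in the sense of distributions. ∎

In particular $\mathcal A$ is differentiable for $c>\zeta$. Since $T_c$ attains the supremum defining $\mathcal A(c)$,
$$\operatorname{vol}T_c=\mathcal A'(c)=\mu([\zeta,c])\qquad(c>\zeta). \tag{4.1}$$

## 5. Proof of Theorem A(3)

Define an $(n-1,n-1)$-form $\Omega=nh\chi^{n-1}-\partial\Theta/\partial\chi$. The derivative of $h$ in the direction $\xi$ is $-\xi\wedge\Omega/\chi^n$, so $\Omega>0$. For smooth convex $\Phi$, integration by parts gives
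$$\frac d{dt}\int\Phi(h)\chi_t^n=\int\Phi''(h)F'(h)\,dh\wedge d^ch\wedge\Omega\le0. \tag{5.1}$$
Write $\nu\preceq\nu'$ if $\int\Phi\,d\nu\le\int\Phi\,d\nu'$ for all convex $\Phi$. The measures $\mu_{\chi_t}$ decrease in this order and are supported in a fixed compact subset of $(0,\infty)$. Their moments converge, so they converge to a measure $\mu_\infty\preceq\mu_{\chi_0}$.

*Step 1: each flow minimizes one strictly convex energy.* Put $\Phi_F(s)=-sF(s)$. Then $\Phi_F''\ge-F'>0$. Let
$$E_\Theta(\varphi)=\int_0^1\!\!\int_X\varphi\,\Theta(\chi_{s\varphi})\,ds .$$
Its differential is the positive measure $\Theta(\chi_\varphi)$, whose mass is fixed. So $E_\Theta$ is Lipschitz for the sup norm. Along the flow, $\frac d{dt}E_\Theta(\varphi_t)=-\int\Phi_F\,d\mu_{\chi_t}$, and hence
$$E_\Theta(\varphi_t)/t\to-\int\Phi_F\,d\mu_\infty .$$
By the maximum principle, two solutions with different initial potentials stay a bounded distance apart. Therefore $\int\Phi_F\,d\mu_\infty$ does not depend on the initial metric. By (5.1) it equals
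$$I_F:=\inf_\chi\int\Phi_F\,d\mu_\chi .$$

*Step 2: it minimizes all moments.* Fix an integer $p\ge1$. The function $F_p(s)=-s^p$ satisfies our hypotheses. Start the $F_p$-flow at the metric $\chi_t$ of the $F$-flow, and let $\nu_t$ be its limit measure. Then
$$\nu_t\preceq\mu_{\chi_t},\qquad \int s^{p+1}d\nu_t=I_{F_p},\qquad \int\Phi_F\,d\nu_t\ge I_F .$$
A subsequential limit $\nu$ as $t\to\infty$ satisfies $\nu\preceq\mu_\infty$ and $\int\Phi_F\,d\nu\ge\int\Phi_F\,d\mu_\infty$. These two measures have the same mass and mean, so
$$0\ge\int\Phi_F\,d(\mu_\infty-\nu)=\int\Phi_F''(c)\Big[\int(c-s)_+\,d(\mu_\infty-\nu)(s)\Big]dc .$$
The bracket is nonnegative, so it vanishes and $\nu=\mu_\infty$. Thus $\int s^{p+1}d\mu_\infty=I_{F_p}$ for every $p$.

*Step 3.* It follows that $\mu_\infty$ depends on neither $F$ nor the initial metric. In particular $\mu_\infty\preceq\mu_\chi$ for every $\chi$. Since $\mu_\infty$ is a limit of such measures, it realizes the infimum of every convex energy. By A(1), $\int(c-s)_+d\mu_\infty(s)=\mathcal A(c)$. Differentiating twice gives $\mu_\infty=\mu$. ∎

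## 6. Completion of the proof of Theorem B

Call $\psi$ a *barrier at level $c$* if it has analytic singularities, $\chi_\psi$ is a Kähler current, and $P(\chi_\psi)\le c-\eta$ for some $\eta>0$.

**Proposition 6.1.** There is a barrier at level $\zeta$.

*Proof.* Take $K=2\zeta+3$, and let $\varepsilon$ be the constant in case (b). It does not depend on the manifold. Let $0<\delta<1/2$.

By (R) applied to $T_\zeta$, there is a composition of blow-ups $\pi:Y\to X$ with $\pi^*\alpha=[\vartheta]+[D]$. Here $D$ is effective, $\vartheta$ is smooth and semipositive, and $h(\vartheta)\le\zeta+\delta$ relative to $\pi^*\omega$ on a dense open set.

Choose a Kähler form $\kappa$ on $Y$ with $\pi^*\alpha=[\kappa]+[D']$, $D'$ effective. Put $\vartheta'=\vartheta+\delta\kappa$ and $\omega'=\pi^*\omega+s\kappa$. For small $s>0$ we have $h(\vartheta')\le\zeta+2\delta<K/2$ on all of $Y$, relative to $\omega'$. Also $\int\omega'^n\ge\beta^n$ and $\int\vartheta'^n\le(1+\delta)^n\alpha^n$.

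Lemma 3.4 on $(Y,\omega')$ gives a positive current $S\in[\vartheta']$ with
$$P(S)\le\gamma\le\zeta+2\delta-\frac{\varepsilon\beta^n}{(1+\delta)^n\alpha^n}.$$
Then $T=(1+\delta)^{-1}\pi_*(S+[D]+\delta[D'])$ lies in $\alpha$ and satisfies $P(T)\le(1+\delta)^n\gamma$. This constant is less than $\zeta$ for small $\delta$. Apply (R) to $T$. ∎

**Proposition 6.2.** Let $\psi$ be any barrier at level $\zeta$, and put $b(t)=\int\varphi_t\,dV$. Along (1.1),
$$\psi-C\le\varphi_t-b(t)\le C,\qquad \lambda_1\le Ce^{-N\psi}.$$

*Proof.* The functions $\varphi_t-b(t)$ are bounded above, and bounded in $L^1$, by compactness.

Choose $\delta,\eta>0$ so that $B=\chi_\psi-\delta\omega$ satisfies $B\ge\delta\omega$ and $P(B)\le\zeta-3\eta$ off the poles. For $\chi\ge B$ we have $h(\chi)\le P(B)+C/\lambda_1(\chi)$. So there is $R$ such that
$$\chi\ge B,\quad \lambda_1(\chi)\ge R\quad\Longrightarrow\quad h(\chi)\le\zeta-2\eta. \tag{6.1}$$

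Since $h(\chi_t)$ is bounded, Maclaurin's inequality gives $dV\le C\chi_t^n$. By Theorem A, the $dV$-measure of $\{h(\chi_t)\le\zeta-\eta/2\}$ tends to $0$. Hence there is $t_0$ such that
$$b'(t)\le F(\zeta-\eta)\qquad(t\ge t_0).$$
Put $\theta=F(\zeta-2\eta)-F(\zeta-\eta)>0$ and $w=\varphi-b-\psi$. The function $w$ tends to $+\infty$ at the poles of $\psi$.

*Lower bound.* It suffices to bound $m=w(x_1,t_1)$ when this is the minimum of $w$ over $X\times[0,t_1]$ and $t_1\ge t_0+1$. Use a coordinate ball $\{|z|<1\}$ of uniform size centred at $x_1$. Fix $\epsilon<\theta$ with $\epsilon\,dd^c|z|^2\le\delta\omega$, and put
$$\tilde w=w+\epsilon(|z|^2+t_1-t)\qquad\text{on }\{|z|<1\}\times(t_1-1,t_1].$$
Then $\tilde w\ge m+\epsilon$ on the parabolic boundary.

Let $\Gamma$ be the set where $\tilde w\le m+\epsilon$, $\partial_t\tilde w\le0$ and $D^2\tilde w\ge0$. Consider affine functions $p\cdot z+s$ with $|p|<\epsilon/4$ and $m+\epsilon/4<s<m+\epsilon/2$. Each is first touched by $\tilde w$ at a point of $\Gamma$. The area formula for the map $(D\tilde w,\tilde w-z\cdot D\tilde w)$ gives the Krylov–Tso inequality
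$$\int_\Gamma|\partial_t\tilde w|\det D^2\tilde w\ge c_n\epsilon^{2n+1}.$$

On $\Gamma$ we have $\chi_t\ge B$ and $F(h)\le b'+\epsilon<F(\zeta-2\eta)$. So $\lambda_1\le R$ by (6.1). This bounds the trace of the semipositive matrix $D^2\tilde w$, and hence the integrand. Thus $|\Gamma|$ has a uniform positive lower bound. On $\Gamma$ we also have $\varphi-b\le m+\epsilon+\sup\psi$. The $L^1$ bound now gives $m\ge-C$.

*Second-order bound.* Take $N=C_0/\delta$. Consider a maximum of $\log\lambda_1-Nw$ on $X\times[t_0,t_1]$ attained at a time later than $t_0$. By (3.1), at that point
$$0\le b'-\dot\varphi+\mathcal L(\chi-B).$$
Let $B'$ be $B$ with $R$ added to its $(1,\bar1)$ entry. Then $G(B')\ge F(\zeta-2\eta)$ by (6.1). Concavity gives
$$\mathcal L(\chi-B)\le\dot\varphi-G(B')+RG_1 .$$
Hence $\theta\le RG_1\le C/\lambda_1$ at the maximum. Together with $w\ge-C$, this yields $\lambda_1\le Ce^{Nw}\le Ce^{-N\psi}$ everywhere. ∎

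**Convergence.** Fix a barrier $\psi_*\le0$ at level $\zeta$, and let $Z$ be its pole set. By Proposition 6.2 and the bound on $h$, the flow is uniformly parabolic on compact subsets of $X\setminus Z$. The Evans–Krylov and Schauder estimates bound all derivatives of $\chi_t$ there.

Given $t_j\to\infty$, pass to a subsequence such that $\chi_{t_j}\to T$ weakly and $\chi_{t_j+s}$ converges smoothly on compact subsets of $(X\setminus Z)\times[0,1]$. For $\Phi(s)=s^2$, the right side of (5.1) is integrable in time. Hence $dh=0$ for the limit flow, and $h(T)$ is a constant $c$ on the connected set $X\setminus Z$.

By Theorem A(3), $\mu(\{c\})\ge\int_{X\setminus Z}T^n>0$. Theorem A(2) forces $c=\zeta$, and uniqueness gives $T=T_\zeta$. So the whole flow converges as claimed. Also $u_\zeta\ge\psi-O(1)$ for every barrier $\psi$ at level $\zeta$.

**The filtration.** Let $c\ge\zeta$. Replacing $h$ by $h_{\mathcal A(c)}$ adds $\mathcal A(c)$ to every degree and does not change $P$. The minimal slope becomes $c$, and the first current becomes $T_c$. The function $\psi_*$ is still a barrier. So $T_c$ is smooth and Kähler off $Z$, and $u_c$ dominates every barrier at level $c$ up to a constant. Combining this with (R),
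$$\chi_u\ge0,\quad P(\chi_u)\le c-\eta\ \text{ for some }\eta>0\quad\Longrightarrow\quad u\le u_c+O(1). \tag{6.2}$$
Since $P(T_c)\le c$, (R) and (6.2) show that for $\zeta\le c<c'$ there is $\psi$ with analytic singularities such that
$$u_c-O(1)\le\psi\le u_{c'}+O(1). \tag{6.3}$$
This proves B(2) and B(3). By (6.2) with $u=0$, the function $u_c$ is bounded when $c>\max h(\chi_0)$.

It remains to extend (4.1) to $c=\zeta$. Fix $\delta\in(0,1)$. For $c$ close to $\zeta$, convexity of $P$ shows that $(1-\delta)u_c+\delta\psi_*$ satisfies the hypothesis of (6.2) at level $\zeta$. Monotonicity of volume gives
$$\operatorname{vol}T_\zeta\ge(1-\delta)^n\operatorname{vol}T_c\ge(1-\delta)^n\mu(\{\zeta\}).$$
Let $\delta\to0$. The reverse inequality was proved in §4. ∎

## 7. Proof of Theorem C

Put $\Psi_t=\sup_{c\ge\zeta}(u_c+tF(c))$.

*Step 1: $\varphi_t\ge\Psi_t$.* The function $u=(1-\delta)u_c+\delta\psi_*$ is nonpositive, smooth off $Z$, and tends to $-\infty$ along $Z$. It satisfies $h(\chi_u)\le c_\delta:=(1-\delta)^{-n}c$. The maximum principle gives $\varphi_t\ge u+tF(c_\delta)$. Letting $\delta\to0$ gives $\varphi_t\ge u_c+tF(c)$ off $Z$, hence everywhere.

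*Step 2: the energies agree to order $t$.* Fix $c_*>\max h(\chi_0)$ and a partition $\zeta=s_0<\dots<s_r=c_*$. Define bounded potentials
$$\ell_t^{\,j}=\max_{i\ge j}\big(u_{s_i}+tF(s_i)\big),\qquad \ell_t=\ell_t^{\,0}\le\varphi_t .$$
Since $\ell_t^{\,j+1}\le tF(s_{j+1})$, inequality (2.1) and plurifine locality give
$$E(\ell_t^{\,j})-E(\ell_t^{\,j+1})\ge\int\big(u_{s_j}+tF(s_j)-tF(s_{j+1})\big)_+\langle T_{s_j}^n\rangle .$$
Sum over $j$, divide by $t$, and use B(1):
$$\liminf_{t\to\infty}\frac{E(\ell_t)}t\ge F(c_*)\alpha^n+\sum_{j<r}\big(F(s_j)-F(s_{j+1})\big)\,\mu([\zeta,s_j]).$$
As the mesh tends to zero, the right side tends to $\int F\,d\mu$. On the other hand $\frac d{dt}E(\varphi_t)=\int F\,d\mu_{\chi_t}\to\int F\,d\mu$ by Theorem A. Therefore
$$\limsup_{t\to\infty}\frac{E(\varphi_t)-E(\ell_t)}t\longrightarrow0\quad\text{as the mesh tends to }0. \tag{7.1}$$

*Step 3: a comparison function with controlled oscillation.* Fix $\epsilon>0$. Choose $\zeta=c_0<\dots<c_{m+1}$ with $c_m=c_*$ and $F(c_{j-1})-F(c_{j+1})\le\epsilon$. By (6.3), choose $\psi_j$ with analytic singularities such that $u_{c_j}-O(1)\le\psi_j\le u_{c_{j+1}}+O(1)$. Put
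$$H_t=\max_{1\le j\le m}\big(\psi_j+tF(c_{j-1})\big).$$
Then $H_t\le\Psi_t+\epsilon t+O(1)$. By B(2), we also have $\ell_t\le H_t+O(1)$ for every partition in Step 2.

Locally, each $e^{\psi_j}$ is comparable to a Hölder continuous function, and $\psi_m$ is bounded. Hence for large $N$ the oscillation of $H_t$ on balls of radius $e^{-Nt}$ is $O(1)$. By the gradient bound in Lemma 3.2, the same holds for $\varphi_t$. The constant $N$ does not depend on the partition in Step 2.

*Step 4: the upper bound.* Suppose $\varphi_t(x_t)\ge H_t(x_t)+3\epsilon t$ along a sequence $t\to\infty$. For any fixed partition and all large $t$ in the sequence, we then have $\varphi_t-\ell_t\ge2\epsilon t$ on $B_t=B(x_t,e^{-Nt})$.

Cutting off a small multiple of $\log|z|$ gives $\chi_0$-psh functions $g_x=a\log\operatorname{dist}(\cdot,x)+O(1)$, with $a>0$ and bounds independent of $x$. The Monge–Ampère mass of $g_x$ at $x$ is a constant $\kappa>0$. Put $g=\max(g_{x_t},-a(N+1)t)$. For large $t$ we have $\chi_g^n(B_t)\ge\kappa$ and $|g-\varphi_t|\le Mt$, where $M>\epsilon$ is independent of the partition.

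Put $\tau=\epsilon/(2M)$ and $v=(1-\tau)\varphi_t+\tau g-\epsilon t$. Then
$$B_t\subset\{\ell_t<v\}\subset\{\varphi_t-\ell_t>\epsilon t/2\}.$$
The comparison principle and (2.1) give
$$\tau^n\kappa\le\int_{\{\ell_t<v\}}\chi_v^n\le\int_{\{\ell_t<v\}}\chi_{\ell_t}^n\le\frac{2(n+1)}{\epsilon t}\big(E(\varphi_t)-E(\ell_t)\big).$$
For a fine enough partition this contradicts (7.1). Hence $\varphi_t\le\Psi_t+4\epsilon t+O(1)$ uniformly on $X$. Since $\epsilon$ is arbitrary, the first assertion follows.

Finally, $u_c(x)=-\infty$ for $c<\rho(x)$, while $u_c(x)$ is finite for $c>\rho(x)$ by B(2). As $u_c\le0$, we get $\Psi_t(x)/t\to F(\rho(x))$. For $c>\zeta$,
$$\{\rho\ge c\}=\bigcap_{\zeta\le c'<c}\{u_{c'}=-\infty\}.$$
By (6.3) this is an intersection of pole sets of functions with analytic singularities. It is therefore a proper analytic subset. ∎

## 8. The limit can be unbounded on the boundary of the stable cone

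The obstruction below is non-unitary holonomy along a cycle of curves, a mechanism known from Koike's work on nef line bundles [Ko].

**Proposition 8.1.** On some rational surface there is a pair of Kähler classes $(\alpha,\beta)$ on the boundary of the $J$-stable cone such that $u_\zeta$ is unbounded for every Kähler form $\omega\in\beta$.

*Proof.* Blow up four points on each coordinate line of $\mathbb P^2$, away from the vertices. Identify the first line, minus its vertices, with $\mathbb C^*$, and choose two of its points $y,y'$ with $|y|\ne|y'|$. The strict transforms $E_1,E_2,E_3$ form a cycle with $E_i^2=-3$. Let $p_i=E_i\cap E_{i+1}$, with indices modulo $3$.

For a class $L$ orthogonal to all $E_i$, choose a smooth $\theta\in L$ and solve $\theta|_{E_i}+dd^cf_i=0$. Define
$$\Pi(L)=\sum_i\big(f_i(p_i)-f_i(p_{i-1})\big).$$
This is linear in $L$ and independent of the choices.

Suppose $\theta+dd^cu\ge0$ with $u$ bounded. Its restriction to $E_i$ is a positive current of degree zero, so $u|_{E_i}=f_i+\text{const}$. The sum telescopes, and $\Pi(L)=0$.

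For the difference of the exceptional curves over $y$ and $y'$, the Poincaré–Lelong formula shows that $\Pi$ is a nonzero multiple of $\log|y/y'|$. So $\Pi\not\equiv0$. Since the Kähler cone is open, some Kähler class $\kappa$ has orthogonal projection $L=\kappa+\sum b_iE_i$ with $\Pi(L)\ne0$.

The inverse of the matrix $(-E_i\cdot E_j)$ has positive entries, so all $b_i>0$. Thus $L$ is nef and big, but not Kähler. Choose a Kähler class $\beta$ with $\beta^2=L^2$, and put $\alpha=L+\beta$. Then $2\alpha\cdot\beta/\alpha^2=1$.

At slope $1$, the cone condition says that $\alpha-\beta$ is Kähler. It fails here, but it holds if $L$ is replaced by nearby Kähler classes of the same square. So $\alpha$ lies on the boundary of the stable cone.

Finally $\zeta\le1$, so $h(T_\zeta)\le1$ and hence $T_\zeta\ge\omega$. The positive current $T_\zeta-\omega\in L$ cannot have a bounded potential, because $\Pi(L)\ne0$. ∎

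## References

* [BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).
* [Ch] G. Chen, *The J-equation and the supercritical deformed Hermitian–Yang–Mills equation*, Invent. Math. 225 (2021).
* [Chu] J. Chu, *$C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry*, Calc. Var. PDE 55 (2016).
* [DDL] T. Darvas, E. Di Nezza, C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE 11 (2018).
* [DMS] V. Datar, R. Mete, J. Song, *Minimal slopes and bubbling for complex Hessian equations*, arXiv:2312.03370.
* [DP] V. Datar, V. Pingali, *A numerical criterion for generalised Monge–Ampère equations on projective manifolds*, GAFA 31 (2021).
* [DR] T. Darvas, Y. Rubinstein, *Kiselman's principle, the Dirichlet problem for the Monge–Ampère equation, and rooftop obstacle problems*, J. Math. Soc. Japan 68 (2016).
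* [DT] E. Di Nezza, S. Trapani, *Monge–Ampère measures on contact sets*, Math. Res. Lett. 28 (2021).
* [FL] H. Fang, M. Lai, *Convergence of general inverse $\sigma_k$-flow on Kähler manifolds with Calabi ansatz*, arXiv:1203.5253.
* [FL2] H. Fang, M. Lai, *On the geometric flows solving Kählerian inverse $\sigma_k$ equations*, Pacific J. Math. 258 (2012).
* [FLM] H. Fang, M. Lai, X. Ma, *On a class of fully nonlinear flows in Kähler geometry*, J. Reine Angew. Math. 653 (2011).
* [FLZZ] J. Fu, X. Li, D. Zhang, Z. Zhang, *On semistable Hessian type equations*, arXiv:2611.41861.
* [FM] H. Fang, B. Ma, *The J-null locus and local regularity of weak solutions of the semistable J-equation*, arXiv:2609.26340.
* [FZ] Fu, Zhang, *Boundary cases of the J-equation: divisorial rigidity and a global $C^0$ estimate*, arXiv:2608.29736.
* [Ko] T. Koike, *Ueda theory for compact curves with nodes*, Indiana Univ. Math. J. 66 (2017).
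* [Liu] J. Liu, *The J-equation at the birational minimal slope*, arXiv:2609.28411.
* [LS] M. Lejmi, G. Székelyhidi, *The J-flow and stability*, Adv. Math. 274 (2015).
* [Mu] R. Murakami, *Weak solutions of the generalized Monge–Ampère equation and the supercritical deformed Hermitian–Yang–Mills equation: boundary cases*, arXiv:2605.29258.
* [PT] D. H. Phong, T. D. Tô, *Fully non-linear parabolic equations on compact Hermitian manifolds*, Ann. Sci. Éc. Norm. Supér. 54 (2021).
* [SW] J. Song, B. Weinkove, *On the convergence and singularities of the J-flow with applications to the Mabuchi energy*, Comm. Pure Appl. Math. 61 (2008).
* [Sz] G. Székelyhidi, *Fully non-linear elliptic equations on compact Hermitian manifolds*, J. Differential Geom. 109 (2018).
* [WN] D. Witt Nyström, *Monotonicity of non-pluripolar Monge–Ampère masses*, Indiana Univ. Math. J. 68 (2019).
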